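\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\def\dbar{\bar\partial}
\def\ddbar{\partial\dbar}
\def\C{{\mathbb C}}
\def\X{{\mathcal X}}
\def\K{{\mathcal K}}
\def\G{{\mathcal G}}
\def\A{{\mathcal A}}
\def\V{{\mathcal V}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Global strict positivity of Hodge bundles]
{Global strict positivity of Hodge bundles for families of K\"ahler hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The curvature of the Hodge bundles of a fibration can vanish at points
where the Kodaira-Spencer class does not. We show that over a compact
base, and for K\"ahler hyperbolic fibers of any dimension, the total
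curvature is nevertheless bounded from below by an explicit multiple of
the Weil-Petersson area. The period map of a complete family with finite
moduli map is therefore finite, and the topological hyperbolicity
conjecture holds for these families. The main step extends Arakelov's
theorem for smooth families of curves: the top Chern class of the
relative cotangent bundle is nonnegative on every effective divisor. We
also construct a complete, birationally varying family of threefolds of
general type with constant periods.
\end{abstract}

\maketitle

\section{Introduction}

Let $p:\X\rightarrow Y$ be a smooth morphism of projective manifolds,
with connected fibers $X_t$ of dimension $n\geq1$. Unless otherwise
stated $Y$ is a curve, and $\K_t$ denotes the Kodaira-Spencer class at $t$.

In \cite{Berndtsson}, Berndtsson asks if the curvature of
$p_*(\mathcal L+K_{\X/Y})$ is strictly positive wherever $\K_t\neq 0$.
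He proves that it is when $\mathcal L$ is semipositive, and strictly
positive along the fibers. For $\mathcal L$ trivial he shows that the
curvature can vanish at a point with $\K_t\neq0$, already for families of
curves. The untwisted case is the one that carries a flat connection, and
so the one that gives information on the topology of the base. Its
degeneracy is the reason why several properties of moduli spaces have
been established only under a Torelli hypothesis, see
\cite{Viehweg-Zuo}, \cite{Zuo2} and \cite{LSZ}.

We shall prove that for a large class of fibers strict positivity comes
back after integration over $Y$. Following Gromov, \cite{Gromov}, a
compact manifold is {\it K\"ahler hyperbolic} if it has a K\"ahler form
whose lift to the universal cover is the differential of a bounded form.
Examples are compact quotients of bounded symmetric domains, K\"ahler
manifolds homotopy equivalent to a compact manifold of negative curvature, and
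compact submanifolds of moduli spaces of curves with level structure,
\cite{McMullen}. The class is closed under products, submanifolds and
smooth ramified covers. A K\"ahler hyperbolic $n$-fold has ample
canonical bundle (\cite{Chen-Yang}, Theorem 2.11), and its topological
Euler characteristic satisfies $(-1)^n\chi>0$, \cite{Gromov}.

Give the fibers their K\"ahler-Einstein metrics. The class $\K_t$ can
then be measured in two ways. The {\it Weil-Petersson norm}
$\|\K_t\|^2_{WP}$ is the mean value over $X_t$ of $|k_t|^2$, where $k_t$
is the harmonic representative of $\K_t$. The {\it Hodge norm} is
$$
\|\K_t\|^2_H=\sum_j\|\K_t.u_j\|^2,
$$
where $u_j$ is an orthonormal basis of $H^n(X_t,\C)$, and $\K_t$ maps
$H^{a,b}$ to $H^{a-1,b+1}$ by cup product and contraction. The Hodge norm
vanishes exactly when the derivative of the period map of $H^n$ does.

\begin{thm}
Assume that the fibers are K\"ahler hyperbolic, with Euler characteristic
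$\chi$. Then
\be
\int_Y\|\K_t\|_H^2\; i\,dt\wedge d\bar t\;\geq\;
\frac{|\chi|}{12n}\int_Y\|\K_t\|_{WP}^2\; i\,dt\wedge d\bar t .
\ee
In particular the period map of $H^n$ is constant only if the family is
isotrivial.
\end{thm}

By the examples in \cite{Berndtsson}, no such inequality holds between the
integrands. When $n=1$ the quotient of the two integrals is exactly
$|\chi|/6$. This is the identity $K_{\X/Y}^2=12\deg p_*K_{\X/Y}$, and
(1.1) recovers the corresponding inequality up to a factor 2. In higher dimension we assume nothing
about the canonical system, the cotangent bundle or the Hodge numbers of
the fibers.

Theorem 1.1 will follow from a positivity property of the top Chern class.

\begin{thm}
Assume that the fibers are K\"ahler hyperbolic. Then
\be
c_n(\Omega^1_{\X/Y})\cdot W\geq0
\ee
for every effective divisor $W$ on $\X$.
\end{thm}

If $W$ is a fiber, this is Gromov's theorem on the sign of the Euler
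characteristic. If $n=1$, it is Arakelov's theorem that $K_{\X/Y}$ is
nef, \cite{Arakelov}, in the case of a smooth family. Inequalities like
(1.2) usually come from nefness of the vector bundle, as in \cite{FL}.
That is not available here, since a ramified cover can destroy nefness of
the cotangent bundle even on a single fiber, \cite{Wang}.

We write instead $c_n(T_{\X/Y})\cdot W$ as the self intersection of the
diagonal in $W\times_Y\X$. On this space the diagonal is far from being a
primitive class. We show that it becomes primitive in the
$L^2$-cohomology of an infinite covering, and then the Hodge-Riemann
relations give the sign. The use of $L^2$-methods on a covering to which
a given subvariety lifts goes back at least to Napier and Ramachandran,
\cite{NR}. The analytic input is Gromov's spectral estimate.

For bases of higher dimension we obtain the following.

\begin{cor}
Let $Y$ be a projective manifold of any dimension. Assume that the fibers
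of $p$ are K\"ahler hyperbolic and that the family is not isotrivial over
any curve in $Y$. Then the period map of $H^n$ is finite. Moreover:

1. If $Z$ is the normalization of a subvariety of $Y$ of positive
dimension, the image of $\pi_1(Z)$ in $\pi_1(Y)$ contains a free group of
rank two.

2. The cotangent bundle of $Y$ is weakly positive.

3. The universal cover of $Y$ is Stein.
\end{cor}

By the first statement $Y$ is topologically hyperbolic in the sense of
\cite{LSZ}, Definition 1.2. Zuo has conjectured this property for moduli
of manifolds with semiample canonical bundle, \cite{Zuo2}, section 8. It
is known where a Torelli theorem holds, and a weak form is proved in
\cite{LSZ} for elliptic surfaces without multiple fibers. The second
statement answers, for our families, Problem 1.5 a) of Viehweg and Zuo,
\cite{Viehweg-Zuo}.

These results do not settle the two problems in general. We need a
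compact base, and we do not know if the last statement of Theorem 1.1
holds for all canonically polarized fibers. It is false if the fibers
are only assumed to be of general type.

\begin{prop}
There is a smooth family of threefolds of general type and maximal
Albanese dimension over a compact curve, in which every birational class
occurs only finitely many times, and whose variations of Hodge structure
are constant in all degrees.
\end{prop}

Section 2 expresses both sides of (1.1) through Chern numbers and collects
the $L^2$-theory that we need. Theorem 1.2 is proved in section 3. In
section 4 we deduce Theorem 1.1 and Corollary 1.3, and give the example.

\section{Background material}

\subsection{The Griffiths bundles}

Let $H^{a,b}=R^bp_*\Omega^a_{\X/Y}$ and put
$$
\Lambda_k=\bigotimes_{a+b=k}(\det H^{a,b})^{\otimes a}.
$$
Write $\theta_a$ for the map from $H^{a,k-a}$ to $H^{a-1,k-a+1}$ defined
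by $\K_t$. By Griffiths' formula, \cite{Griffiths}, the curvature of
$\det H^{a,k-a}$ is $\|\theta_a\|^2-\|\theta_{a+1}\|^2$, in
Hilbert-Schmidt norms. (For $a=k=n$ this is the trace of the formula in
\cite{Berndtsson}, Theorem 1.1.) The curvature of $\Lambda_k$ is therefore
$\sum_a\|\theta_a\|^2$. Hence $\deg\Lambda_k\geq0$ for all $k$, and
\be
\deg\Lambda_n=\frac1{2\pi}\int_Y\|\K_t\|^2_H\;i\,dt\wedge d\bar t .
\ee

The identity in the next lemma is known. It is the relative form of a
formula of Libgober and Wood, \cite{LW}, and can be found in
\cite{Mordant}. Fang and Lu used this circle of ideas to study complete families
of Calabi-Yau manifolds, \cite{Fang-Lu}.

\begin{lma}
We have
$$
\frac1{12}\,K_{\X/Y}\cdot c_n(\Omega^1_{\X/Y})
=\sum_k(-1)^{n-k}\deg\Lambda_k\leq n\deg\Lambda_n .
$$
\end{lma}

\begin{proof}
Let $x_j$ be the Chern roots of $T_{\X/Y}$, and put
$$
G(y)=\sum_a(-y)^a\,{\rm ch}(\Omega^a_{\X/Y})\,{\rm td}(T_{\X/Y})
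=\prod_j\frac{x_j(1-ye^{-x_j})}{1-e^{-x_j}} .
$$
The Grothendieck-Riemann-Roch theorem gives
$\sum(-1)^k\deg\Lambda_k=\int_\X G'(1)$. Here
$$
G'(1)=-\sum_j\frac{x_j}{e^{x_j}-1}\prod_{l\neq j}x_l ,
$$
whose part of degree $n+1$ is $-c_1(T_{\X/Y})c_n(T_{\X/Y})/12$. This
proves the identity.

For the inequality we discard the terms with $n-k$ odd, which are
nonpositive. If $n-k$ is even, the hard Lefschetz theorem makes $H^k$ a
direct summand of the variation $H^n$, up to a shift of the bidegrees. A
shift changes $\Lambda_k$ by a flat line bundle, so
$\deg\Lambda_k\leq\deg\Lambda_n$. Finally $\Lambda_0$ and $\Lambda_{2n}$
have degree zero, and at most $n$ values of $k$ remain.
\end{proof}

\subsection{The Weil-Petersson area}

Assume that the fibers have ample canonical bundle. Their
K\"ahler-Einstein volume forms define a metric $\phi$ on $K_{\X/Y}$. As
in \cite{Berndtsson}, define a function $c(\phi)$ by
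$$
(i\ddbar\phi)^{n+1}=(n+1)\,c(\phi)\,(i\ddbar\phi)^n\wedge i\,dt\wedge d\bar t.
$$
Schumacher, \cite{Schumacher}, proved that $(1+\Box)c(\phi)=|k_t|^2$ on
each fiber. Thus $c(\phi)\geq0$ and $K_{\X/Y}$ is nef. Since $c(\phi)$
and $|k_t|^2$ have the same mean value, we also get
\be
\mu:=\frac{K_{\X/Y}^{n+1}}{(n+1)K_{X_t}^n}
=\frac1{2\pi}\int_Y\|\K_t\|^2_{WP}\;i\,dt\wedge d\bar t .
\ee

\subsection{Harmonic forms on complete manifolds}

Let $(M,\Omega)$ be a complete K\"ahler manifold, and let $P$ be the
orthogonal projection from $L^2$-forms onto harmonic $L^2$-forms. We use
the following standard facts, see \cite{Gromov}, section 1.

If $a$ is a closed $L^2$-form, then $a-Pa$ is a limit in $L^2$ of
differentials of compactly supported forms. If $\xi$ and $d\xi$ both lie
in $L^2$, then $Pd\xi=0$. The operator $P$ preserves bidegrees, and it commutes
with conjugation, with $*$ and with multiplication by $\Omega$.

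Assume in addition that $\Omega=d\eta$ with $\eta$ bounded. Gromov's
estimate (\cite{Gromov}, Theorem 1.4.A) says that the Laplacian then
satisfies
\be
\langle\Delta a,a\rangle\geq\lambda\|a\|^2
\ee
for compactly supported forms $a$ of degree different from $\dim_\C M$. The
constant $\lambda>0$ depends only on the dimension and on $\sup|\eta|$.

We need (2.3) on certain quotients where the K\"ahler form need not be exact.

\begin{lma}
Let $M_1$ and $M_2$ be complete K\"ahler manifolds, not necessarily
connected, of dimensions $m_1$ and $m_2$, whose K\"ahler forms have
bounded primitives. Let a group $\Gamma$ act on each of them freely and
properly discontinuously by holomorphic isometries. Then an estimate
(2.3) holds on
$$
Z=(M_1\times M_2)/\Gamma
$$
for forms of any degree $k\neq m_1+m_2$.
\end{lma}

\begin{proof}
Forms on $Z$ split orthogonally according to their degrees $(k_1,k_2)$ in
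the two factors. The Laplacian preserves the splitting and equals
$\Delta_1+\Delta_2$, where both terms are nonnegative. So let $a$ have
compact support and degrees $(k_1,k_2)$. Since $k_1+k_2\neq m_1+m_2$, we
may assume by symmetry that $k_1\neq m_1$.

The fibers of $Z\rightarrow M_2/\Gamma$ are copies of $M_1$. On each of
them $a$ is a compactly supported $k_1$-form with values in a fixed
hermitian vector space. We apply (2.3) on each fiber and integrate over
$M_2/\Gamma$. This gives $\langle\Delta_1a,a\rangle\geq\lambda\|a\|^2$.
\end{proof}

\section{The top Chern class}

In this section the fibers are K\"ahler hyperbolic, and we prove Theorem 1.2.

\subsection{A covering of the fiber product}

Let $\G$ be the space of homotopy classes, with fixed endpoints, of paths
in the fibers of $p$. Denote the two endpoint maps by $s$ and $r$. Since
$p$ is a smooth fiber bundle,
$$
(s,r):\G\rightarrow\X\times_Y\X
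$$
is a covering, so $\G$ is a complex manifold of dimension $2n+1$. The
fiber of $q:=p\circ s$ over $t$ is
$$
Z_t=(\tilde X_t\times\tilde X_t)/\pi_1(X_t),
$$
where $\tilde X_t$ is the universal cover of $X_t$. The map $s$ is a
smooth fiber bundle with fiber $\tilde X_t$. The constant paths form a
holomorphic section of $s$. Its image $\mathcal D$ is a compact
submanifold of codimension $n$, with normal bundle $T_{\X/Y}$.

Give $\G$ a metric lifted from $\X\times_Y\X$. For $O$ open in $Y$, let
$\A^k(O)$ be the space of smooth $k$-forms on $q^{-1}(O)$ which, together
with all their covariant derivatives, are square integrable on
$q^{-1}(C)$ for every compact $C\subset O$. This does not depend on the
choice of metric, and $(\A^\bullet,d)$ is a complex of fine sheaves on
$Y$. We use the same letter for a form on $Y$ and its pullback to $\G$.

\begin{lma}
Let $U\subset Y$ be a small coordinate disk, and let $\rho$ be a 2-form
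with compact support in $U$ and integral 1. Then any closed form $a$ in
$\A^{2n+2}(Y)$ can be written
$$
a=d\xi+\rho\wedge\beta,
$$
with $\xi$ in $\A^{2n+1}(Y)$ and $\beta$ a closed form in $\A^{2n}(U)$.
\end{lma}

\begin{proof}
Let $B^k(Z_t)$ be the Fr\'echet space of $k$-forms on $Z_t$ with all
derivatives in $L^2$. We first show that $B^\bullet(Z_t)$ is exact in
degrees $k\neq2n$. We may use the product metric given by a K\"ahler form
on $X_t$ with a bounded primitive on $\tilde X_t$. By Lemma 2.2 and
completeness, $\Delta$ has a bounded inverse on $L^2$-forms of degree
$k$. The elliptic estimates on $Z_t$ are uniform, since $Z_t$ covers a
compact manifold, so the inverse preserves $B^k(Z_t)$. If $b$ is closed,
then
$$
b-dd^*\Delta^{-1}b=d^*d\Delta^{-1}b
$$
is both closed and orthogonal to closed forms. Hence $b=dd^*\Delta^{-1}b$.

A smooth trivialization of $p$ over a disk $D$ identifies $q^{-1}(D)$
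with $D\times Z_t$. This identification lifts a diffeomorphism between spaces
proper over $D$, so it preserves Sobolev spaces over compact subsets of
$D$. By the Sobolev lemma in the variable of $D$, the elements of
$\A^\bullet(D)$ are the smooth forms on $D$ with values in
$B^\bullet(Z_t)$. The homotopy operator of the Poincar\'e lemma on $D$
acts on such forms. Therefore restriction to any fiber over $D$ is an
isomorphism in cohomology.

Thus the only nonzero cohomology sheaf of $\A^\bullet$ is a
local system $\V$ of vector spaces, possibly of infinite dimension, in
degree $2n$. Since the sheaves $\A^k$ are fine, the cohomology of
$\A^\bullet(Y)$ in degree $2n+2$ is $H^2(Y,\V)$. For sections with compact
support in $U$ we get in the same way $H^2_c(U,\V)$. The last space is isomorphic to a
fiber of $\V$, and its elements are represented by the forms $\rho\wedge\beta$,
with $\beta$ pulled back from a closed form in $B^{2n}(Z_t)$.

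Finally $Y\setminus U$ has the homotopy type of a graph, so
$H^2(Y\setminus U,\V)=0$. Hence $H^2_c(U,\V)$ maps onto $H^2(Y,\V)$.
\end{proof}

Next we choose a smooth representative of $\mathcal D$.

\begin{lma}
There is a smooth closed $2n$-form $\tau$ with compact support in $\G$
with the following properties.

1. It has only components of bidegree $(a,b)$ with $a\geq n$, and
$\tau-\bar\tau$ is the differential of a smooth form with compact support.

2. If $W$ is an irreducible divisor in $\X$ and $W^\circ$ is a nonempty
Zariski open subset of its regular part, then
\be
\int_{s^{-1}(W^\circ)}\tau\wedge\tau=c_n(T_{\X/Y})\cdot W .
\ee
\end{lma}

\begin{proof}
Consider the complex of smooth forms and the complex of currents on $\G$
having only components with $a\geq n$. Both consist of fine sheaves. By the
Dolbeault lemma the inclusion of the first in the second is a
quasi-isomorphism, so they have the same cohomology with compact
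supports. The current of integration on $\mathcal D$ lies in the second
complex, and we let $\tau$ be a cohomologous element of the first. Since
the current is real, $\tau$ and $\bar\tau$ have the same class in
$H^{2n}_c(\G,\C)$. This proves the first statement.

Let $g:V\rightarrow W\subset\X$ be a resolution of singularities, and put
$\G_V=V\times_\X\G$, the fiber product being taken along $s$. The map from
$\G_V$ to $\G$ is proper and transversal to $\mathcal D$. The pullback of
$\tau$ is therefore a compactly supported Poincar\'e dual of the preimage
of $\mathcal D$. This preimage is a copy of $V$ with normal bundle
$g^*T_{\X/Y}$, so the integral of $\tau\wedge\tau$ over $\G_V$ is the
Euler number of that bundle. Since $\G_V$ and $s^{-1}(W^\circ)$ agree
outside sets of measure zero, (3.1) follows.
\end{proof}

\subsection{A complete metric over the divisor}

It is enough to prove (1.2) for $W$ irreducible. If $W$ is a fiber it is
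Gromov's theorem, so we assume that $W$ maps onto $Y$. Since $W$ may be
singular, we work on an open part of it with a metric of Poincar\'e type.

Take a section $\sigma$ of a sufficiently ample line bundle on $\X$ that
vanishes at the singular points of $W$ and at the critical points of $p$
on the regular part of $W$, but not on all of $W$. Then
$$
W^\circ=W\setminus\{\sigma=0\}
$$
is smooth, and $p$ is a submersion on it. Give the line bundle a metric
whose curvature $\omega$ is a K\"ahler form, scaled so that
$\psi:=\log|\sigma|^2\leq-2$. Put $u=-\log(-\psi)$. Where $\sigma\neq0$ we
have $i\ddbar\psi=-\omega$, and hence
\be
\omega^\circ:=\omega+i\ddbar u
=\Big(1-\frac1{|\psi|}\Big)\omega+i\partial u\wedge\dbar u .
\ee
We read off that $\omega^\circ\geq\omega/2$, and that
$$
\omega^\circ=\omega+d\eta,\qquad \eta={\rm Re}\,(i\dbar u),
$$
with $\eta$ bounded for $\omega^\circ$. The function $-u$ is an exhaustion
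of $W^\circ$ with bounded gradient, so $\omega^\circ$ is complete on
$W^\circ$.

The volume of $W^\circ$ is finite. Indeed, by (3.2),
$$
(\omega^\circ)^n\leq\omega^n+n\,i\partial u\wedge\dbar u\wedge\omega^{n-1}.
$$
Pass to a resolution of $W$ on which $\sigma$ is locally a monomial in the
coordinates $z_j$. There $|\partial u|^2$ is at most a constant times
$1+\sum|z_j|^{-2}(\log|z_j|)^{-2}$, which is integrable near the origin.

Now let
$$
M=s^{-1}(W^\circ),\qquad\Omega=s^*\omega^\circ+r^*\omega .
$$
Then $M$ is a covering of the closed submanifold $W^\circ\times_Y\X$ of
$W^\circ\times\X$. Therefore $(M,\Omega)$ is a complete K\"ahler manifold
of dimension $2n$.

\begin{lma}
If $a$ lies in $\A^k(O)$, its restriction to $M\cap q^{-1}(C)$ is square
integrable with respect to $\Omega$, for every compact $C\subset O$.
\end{lma}

\begin{proof}
On $M$ we have $2\Omega\geq s^*\omega+r^*\omega$. The pointwise norm of the
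restriction is therefore at most a constant times $|a|$, the norm of $a$
on $\G$.

Since $p$ is a submersion of compact manifolds, every tangent vector $v$
of $W^\circ$ has a lift to $M$ whose image under $r$ has length at most a
constant times $|v|_\omega$. Hence the volume element of $\Omega$ is
bounded by a constant times the product of the volume elements of
$(W^\circ,\omega^\circ)$ and of the fibers $s^{-1}(x)$.

Finally $s$ is trivial over small balls in $\X$, by lifts of
trivializations of $\X\times_Y\X$. The Sobolev lemma in the variable of
the ball shows that
$$
\int_{s^{-1}(x)}|a|^2
$$
is bounded for $x$ in $p^{-1}(C)$. As $W^\circ$ has finite volume, the
lemma follows.
\end{proof}

The map $q$ is a submersion on $M$. Its nonempty fibers $M_t$ are complete
manifolds of dimension $2n-1$.

\begin{lma}
If $\alpha$ and $\beta$ are smooth closed $L^2$-forms on $M_t$, of degrees
$2n-2$ and $2n$, then
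$$
\int_{M_t}\beta\wedge\alpha=0 .
$$
\end{lma}

\begin{proof}
Let $\tilde W_t$ be the preimage of $W^\circ\cap X_t$ in $\tilde X_t$. Then
$$
M_t=(\tilde W_t\times\tilde X_t)/\pi_1(X_t),
$$
with the metric $\omega^\circ$ on the first factor and $\omega$ on the
second. Choose a K\"ahler form $\omega'\geq\omega$ on $X_t$ that has a
bounded primitive on $\tilde X_t$. Replace the two metrics by
$$
\omega'+d\eta=\omega^\circ+(\omega'-\omega)\qquad\text{and}\qquad\omega' .
$$
These are uniformly equivalent to the old ones, so they are complete and
give the same $L^2$-forms. Both have bounded primitives. Since
$2n-2\neq 2n-1$, Lemma 2.2 shows that there is no nonzero harmonic
$L^2$-form of degree $2n-2$ on $M_t$. Thus $\alpha$ is a limit in $L^2$ of
differentials of compactly supported forms, and the lemma follows from
Stokes' theorem.
\end{proof}

\subsection{Primitivity of the diagonal}

By Lemma 3.3 the restriction of $\tau$ to $M$ lies in $L^2$. Let
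$$
h=P(\tau|_M)
$$
be its harmonic projection for the metric $\Omega$. By the first part of
Lemma 3.2, $h$ is real and has only components with $a\geq n$. Hence $h$
has bidegree $(n,n)$.

\begin{lma}
The form $h$ is primitive, that is $\Omega\wedge h=0$.
\end{lma}

\begin{proof}
The form $(s^*\omega+r^*\omega)\wedge\tau$ is closed and has compact
support in $\G$. By Lemma 3.1 it equals $d\xi+\rho\wedge\beta$. On $M$ we
therefore have
$$
\Omega\wedge\tau=d(s^*\eta\wedge\tau+\xi)+\rho\wedge\beta .
$$
The forms $s^*\eta$ and $s^*d\eta$ are bounded for $\Omega$. Lemma 3.3 then
shows that $s^*\eta\wedge\tau+\xi$, its differential and $\rho\wedge\beta$
all lie in $L^2$. Applying $P$ we get
\be
\Omega\wedge h=P(\rho\wedge\beta).
\ee

Let $\alpha=*(\Omega\wedge h)$. This is a real harmonic $L^2$-form of
degree $2n-2$, so it is smooth and closed. By (3.3) and Fubini's theorem,
$$
\|\Omega\wedge h\|^2=\int_M\rho\wedge\beta\wedge\alpha
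=\int_U\rho\int_{M_t}\beta\wedge\alpha .
$$
The differential of $q$ is bounded on $(M,\Omega)$. By the coarea formula,
the restrictions of $\alpha$ and $\beta$ to $M_t$ therefore lie in $L^2$
for almost every $t$ in $U$. For such $t$ the inner integral vanishes by
Lemma 3.4.
\end{proof}

A primitive $(n,n)$-form in dimension $2n$ satisfies $*h=(-1)^nh$.
Moreover $\tau-h$ is a limit in $L^2$ of differentials of compactly
supported forms on $M$. Using (3.1) we obtain
\be
c_n(\Omega^1_{\X/Y})\cdot W=(-1)^n\int_M\tau\wedge\tau
=(-1)^n\int_Mh\wedge h=\|h\|^2 .
\ee
This proves Theorem 1.2.

\bigskip

{\bf Remark:} Lemma 3.1 depends only on the diffeomorphism type of the
fibers, and Lemma 3.4 was used only for $t$ in $U$. So Theorem 1.2 holds
as soon as the fibers over some nonempty open subset of $Y$ are K\"ahler
hyperbolic. \qed

\section{The period map}

We can now prove Theorem 1.1. Let $\mu$ be the number in (2.2). If $\mu=0$
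there is nothing to prove. Otherwise take a rational number $\mu'$ with
$0<\mu'<\mu$. The classes $K_{\X/Y}$ and $\mu'X_t$ are nef, and
$$
K_{\X/Y}^{n+1}>(n+1)\,K_{\X/Y}^n\cdot\mu'X_t .
$$
By Siu's numerical criterion (\cite{Lazarsfeld}, Theorem 2.2.15), this
inequality implies that $K_{\X/Y}-\mu'X_t$ is big. Some positive multiple
of it is then effective, and Theorem 1.2 gives
$$
K_{\X/Y}\cdot c_n(\Omega^1_{\X/Y})\geq\mu'\,X_t\cdot c_n(\Omega^1_{\X/Y})
=\mu'|\chi| .
$$
We have no control of the singularities of this effective divisor, which is
why arbitrary divisors were needed in Theorem 1.2. Letting $\mu'$ tend to
$\mu$ and using Lemma 2.1, we find
\be
12n\deg\Lambda_n\;\geq\; K_{\X/Y}\cdot c_n(\Omega^1_{\X/Y})\;\geq\;
\frac{|\chi|}{(n+1)K_{X_t}^n}\,K_{\X/Y}^{n+1}.
\ee
By (2.1) and (2.2), the inequality between the outer terms is (1.1).

If the period map of $H^n$ is constant, the left hand side of (1.1) is zero.
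Since $\chi\neq0$, the Kodaira-Spencer class then vanishes identically, and the
family is isotrivial. This completes the proof of Theorem 1.1.

\subsection{Bases of higher dimension}

Let $Y$ be as in Corollary 1.3, and let $C$ be the normalization of a curve
in $Y$. By Theorem 1.1 the period map is not constant on $C$. A fiber of
the period map of positive dimension would contain a curve, so the period
map is finite.

A polarized variation of Hodge structure with finite monodromy on a compact
curve has constant period map, by the theorem of the fixed part,
\cite{Griffiths}. The monodromy group of $H^n$ over $C$ is therefore
infinite. The identity component of its Zariski closure is semisimple by
Deligne's theorem (\cite{Deligne}, section 4.2), so the group is not
virtually solvable. By the Tits alternative it contains a free group of
rank two. The same holds for any smooth compact curve with a nonconstant
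map to $Y$. Applying this to the normalization of a curve in $Z$ we get the
first statement.

The period map is immersive at a general point, and Zuo has shown that the
cotangent bundle of the base is then weakly positive, \cite{Zuo1}. This is
the second statement.

For the third, let $N$ be the rank of $H^n$. Let $Y'$ be the covering of $Y$
given by the intersection of the kernels of all semisimple representations
of $\pi_1(Y)$ in $GL_N(\C)$. Eyssidieux proved that $Y'$ is holomorphically
convex, \cite{Eyssidieux}. The monodromy of $H^n$ is one of these
representations, and it is infinite on every curve. Hence $Y'$ has no
compact subvariety of positive dimension, and so it is Stein. Its
universal cover is then Stein as well, and Corollary 1.3 is proved.

\subsection{An example with constant periods}

We finally prove Proposition 1.4. The threefolds are quotients of products
of curves, of the kind introduced by Ein and Lazarsfeld, \cite{EL}, with
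twists by torsion line bundles as in \cite{CDJ}. We let one of the three
curves move in a Kodaira fibration.

By \cite{Kodaira} there are a curve $\Sigma$ of genus at least 2, a compact
curve $Y$, and a double cover $\mathcal C\rightarrow\Sigma\times Y$ branched
along two disjoint sections, such that the smooth family
$\mathcal C\rightarrow Y$ is not isotrivial. Call its fibers $C_t$ and the
covering involution $\iota$.

For $j=1,2$ let $E_j$ be an elliptic curve. Let $D_j$ be the fiber product
of a ramified double cover of $E_j$ and a connected unramified double cover
$E_j'$. These two covers give commuting involutions $a_j$ and $b_j$ of
$D_j$, with $D_j/a_j=E_j'$. The involution $a_j$ has fixed points, while
$b_j$ and $a_jb_j$ have none. Since $b_j$ acts on $E'_j$ as a translation,
\be
\text{every class in $H^*(D_j)$ fixed by $a_j$ is also fixed by $b_j$.}
\ee

The group $G=\langle\iota,a_1,b_1,a_2,b_2\rangle\cong({\mathbb Z}/2)^5$ acts on
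$P_t=C_t\times D_1\times D_2$. Define characters $\epsilon_1$ and
$\epsilon_2$ of $G$ by letting $\epsilon_1=-1$ on $\iota,a_1,b_2$ and
$\epsilon_2=-1$ on $\iota,a_2,b_1$, with the value 1 on the other
generators. Let $G_0$ be the intersection of their kernels.

The elements of $G$ with fixed points form the subgroup
$\langle\iota,a_1,a_2\rangle$, and the only nontrivial one in $G_0$ is
$\iota a_1a_2$. So $P_t/G_0$ has only isolated singularities, of type
$\C^3/\pm1$. These are terminal, and the canonical divisor is ample. In the
family $(\mathcal C\times D_1\times D_2)/G_0$ the singular points form
disjoint sections. Blowing them up we obtain a smooth family
$\X\rightarrow Y$. Its fibers are of general type, with canonical models
$P_t/G_0$, and they are generically finite over
$\Sigma\times E_1\times E_2$.

The cohomology of $P_t/G_0$ is the sum of the eigenspaces of $H^*(P_t)$ for
the characters $1$, $\epsilon_1$, $\epsilon_2$ and $\epsilon_1\epsilon_2$. By
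the K\"unneth formula and (4.2) for $j=2$, the eigenspace of $\epsilon_1$ is
zero. By (4.2) for $j=1$, so is that of $\epsilon_2$. The two remaining
characters are trivial on $\iota$, so their eigenspaces are fixed subspaces
of $H^*(\Sigma\times D_1\times D_2)$. The cohomology of $X_t$ is obtained by
adding the class of each exceptional plane and of a line in it. These
classes are flat and single valued over $Y$. Hence all the variations of
Hodge structure are constant.

Suppose that infinitely many fibers $X_t$ were birational to each other.
Their canonical models would then be isomorphic to one variety $Q$. Each
of the corresponding $P_t$ is a cover of $Q$ of degree 8, unramified over
the regular part, and there are only finitely many such covers. By the
theorem of de Franchis, each of them maps onto only finitely many curves of
genus at least 2. So infinitely many of the curves $C_t$ would be
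isomorphic. This is impossible, since $\mathcal C\rightarrow Y$ is not
isotrivial and $Y$ is a compact curve. Proposition 1.4 follows.

\end{document}
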